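\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\eps}{\epsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{remark}[theo]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}
\newenvironment{pf}{{\it Proof.}}{\hfill$\square$\vspace{3mm}}

\title{Rohlin flows on $\Oi$ and on other Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

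\begin{document}
\maketitle

\begin{abstract}
A quasi-free flow on $\Oi$, diagonal or not, is shown to have the Rohlin property exactly when its crossed product is simple. A corresponding criterion holds for quasi-free actions of all second countable locally compact groups. For an arbitrary flow $\alpha$ on a unital separable nuclear simple C$^*$-algebra, $\alpha\otimes\id_{\Oi}$ has the Rohlin property if and only if $\alpha$ is pointwise outer and has a simple crossed product. On a unital Kirchberg algebra the Rohlin flows are precisely the pointwise outer, $\JS$-absorbing flows whose crossed product is simple and purely infinite.
\end{abstract}

\section{Introduction}

A flow $\alpha$ on a unital C$^*$-algebra $A$ is a {\em Rohlin flow}, or has the {\em Rohlin property} \cite{K96}, if each $p\in\R$ admits a central sequence of unitaries $u_n\in A$ with $\alpha_t(u_n)-e^{ipt}u_n\to0$ uniformly for $|t|\leq1$. Szab\'o \cite{Sz} proved that a unital Kirchberg algebra (a separable nuclear purely infinite simple C$^*$-algebra) has only one Rohlin flow up to cocycle conjugacy. The problem that remains, and the subject of this paper, is to recognize the Rohlin property in a given flow.

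We begin with the Cuntz algebra $\Oi$. It is generated by a separable infinite-dimensional Hilbert space $H\subset\Oi$ with $\xi^*\eta=\lan\xi,\eta\ran1$. A continuous unitary representation $U$ of a group on $H$ extends to an action on $\Oi$, called {\em quasi-free}. Bratteli, Kishimoto and Robinson \cite{BKR} considered flows $U$ which are diagonal, with eigenvalues $e^{ip_kt}$. They proved the Rohlin property when {\em finitely many} of the $p_k$ generate $\R$ as a closed subsemigroup. (For the earlier case of $\mathcal{O}_n$ see \cite{K05}.) This leaves out sequences such as $(-1,1/2,1/3,\ldots)$, as well as all non-diagonal $U$. The complete answer is as follows.

\begin{theo}\label{T1}
Let $\alpha$ be the quasi-free flow on $\Oi$ defined by an arbitrary unitary flow $U$ on $H$. The following conditions are equivalent.
\begin{enumerate}
\item $\alpha$ has the Rohlin property.
\item $\Oi\times_\alpha\R$ is simple and purely infinite.
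\item $\Oi\times_\alpha\R$ is simple.
\item The spectrum of the generator of $U$ generates $\R$ as a closed subsemigroup.
\end{enumerate}
\end{theo}

For a general group the role of the Rohlin property is played by the {\em isometric shift-absorption} of Gabe and Szab\'o \cite{GS}, which is recalled in Section 2. Let $\Gamma(U)=\bigoplus_{n\geq0}U^{\otimes n}$ be the Fock representation. We obtain \ref{T1} from:

\begin{theo}\label{T2}
Let $G$ be a second countable locally compact group and $U$ a continuous unitary representation of $G$ on $H$. The quasi-free action of $G$ on $\Oi$ defined by $U$ is isometrically shift-absorbing if and only if $\Gamma(U)$ weakly contains the regular representation of $G$.
\end{theo}

The discrete case follows from \cite[3.15]{GS}, and the compact case is due to Izumi \cite[7.2]{Iz}. Quasi-free actions of compact groups on $\mathcal{O}_n$ are treated in \cite{Iz,MuS}.

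One would like to have the equivalence of (1) and (2) in \ref{T1} for every flow on a Kirchberg algebra. Kishimoto's criterion (see \cite{K03} and \cite[2.1]{BKR}) adds to (2) the requirement that each $\alpha_t$ be approximately inner by means of almost invariant unitaries, and verifying this requirement takes up most of \cite{BKR}. Some addition to (2) is needed (see \ref{ex}), because a Rohlin flow is {\em pointwise outer}, i.e., $\alpha_t$ is outer for all $t\neq0$. Our main result says that, up to tensoring with a trivial flow, there is no other obstruction.

\begin{theo}\label{T3}
Let $\alpha$ be a flow on a unital separable nuclear simple C$^*$-algebra $A$. The flow $\alpha\otimes\id$ on $A\otimes\Oi$ has the Rohlin property if and only if $\alpha$ is pointwise outer and $A\times_\alpha\R$ is simple.
\end{theo}

\begin{theo}\label{T4}
Let $\alpha$ be a flow on a unital Kirchberg algebra $A$ and let $\JS$ be the Jiang--Su algebra. The following conditions are equivalent.
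\begin{enumerate}
\item $\alpha$ has the Rohlin property.
\item $\alpha$ is pointwise outer, $A\times_\alpha\R$ is simple and purely infinite, and $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\JS$.
\end{enumerate}
\end{theo}

The universal coefficient theorem is not assumed. All three conditions in (2) are necessary, but we have not been able to decide whether the last one follows from the first two. These theorems are flow versions of Nakamura's theorem \cite{Na} that an aperiodic automorphism of a unital Kirchberg algebra has the Rohlin property. They are also C$^*$-counterparts of the recent theorem of Houdayer and Marrakchi \cite{HM} that an outer flow with full Connes spectrum on the hyperfinite II$_1$ factor has the Rohlin property.

Let us indicate the method. By nuclearity it suffices to find approximate eigenvectors which compress $A$ to an invariant state; they need not be central (Section 2). For quasi-free actions we construct them explicitly (Section 3). For a general flow we first look for finite columns over $A$ with this property, and then use $\Oi$ or $\JS$ to turn a column into a single element (Section 4). If no such columns exist, the Hahn--Banach theorem yields an obstruction in some von Neumann algebra generated by $A$, on which the flow need not be outer. In Section 5 we average this obstruction into a relative commutant. The {\em resonance} phenomenon discovered in \cite{HM} leaves three possibilities for that commutant, and we exclude the obstruction in each of them. Consequences for cocycle conjugacy are collected in Section 6.

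\section{Rohlin property}

Inner products are conjugate linear in the first variable. Let $G$ be a second countable locally compact group with left regular representation $\lambda$, and let $\alpha$ be an action of $G$ on a unital separable C$^*$-algebra $A$. Put $A_\infty=\ell^\infty(A)/c_0(A)$. The action is {\em isometrically shift-absorbing} if there is a linear map $s:L^2(G)\to A_\infty\cap A'$ such that
$$
s(\xi)^*s(\eta)=\lan\xi,\eta\ran1,\qquad \alpha_g(s(\xi))=s(\lambda_g\xi).
$$
We will use the following known results.

\begin{theo}\label{known}
Let $\alpha$ be a flow on a unital Kirchberg algebra $A$.
\begin{enumerate}
\item {\rm \cite{K96}} If $\alpha$ is a Rohlin flow, $A\times_\alpha\R$ is simple and purely infinite.
\item {\rm \cite[Theorem A]{Sz}} Any two Rohlin flows on $A$ are cocycle conjugate.
\item {\rm \cite[6.15]{GS}} $\alpha$ is a Rohlin flow if and only if it is isometrically shift-absorbing.
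\end{enumerate}
\end{theo}

A {\em column} over $A$ is an element of $M_{m1}(A)$ for some $m$, its {\em length}. For columns $y,y'$ and $x\in A$ we write $y^*xy'=\sum_ly_l^*xy'_l$. The action $\alpha$ is applied to matrices entrywise.

Let $\Phi$ be either $\id_A$ or a state of $A$, regarded as a map into $\C1$. We say that $\alpha$ satisfies $S(\Phi)$ if, for any $\xi_1,\ldots,\xi_r\in L^2(G)$, finite $F\subset A$, compact $K\subset G$ and $\eps>0$, there are columns $y_1,\ldots,y_r$ of a common length such that
\begin{equation}\label{S}
\|y_i^*x\alpha_g(y_j)-\lan\xi_i,\lambda_g\xi_j\ran\Phi(x)\|<\eps,\qquad x\in F,\ g\in K.
\end{equation}
If the length can always be taken to be one, we say that $\alpha$ satisfies $S_1(\Phi)$. The case $x=1$, $g=e$ bounds $\|y_i\|$. Hence we may allow $F$ to be compact, and it is enough to check (\ref{S}) for $x$ and $\xi_i$ in total subsets.

\begin{lem}\label{A1}
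If $\alpha$ satisfies $S_1(\id)$, it is isometrically shift-absorbing.
\end{lem}
\begin{pf}
Apply (\ref{S}) to an orthonormal basis $(\xi_i)$ with increasing $r,F,K$ and with $\eps\to0$. This gives $s(\xi_i)\in A_\infty$. Extending by linearity and continuity we obtain a map $s$ with
$$
s(\xi)^*x\alpha_g(s(\eta))=\lan\xi,\lambda_g\eta\ran x,\qquad x\in A,\ g\in G.
$$
This identity gives $z^*z=0$ both for $z=xs(\xi)-s(\xi)x$ and for $z=\alpha_g(s(\xi))-s(\lambda_g\xi)$.
\end{pf}

The next lemma combines a familiar use of nuclearity (cf.\ \cite{KP,MS}) with Fell's absorption principle (cf.\ \cite[Section 3]{GS}).

\begin{lem}\label{A2}
Let $A$ be simple, nuclear and infinite-dimensional, and let $\varphi$ be an $\alpha$-invariant state. Then $S(\varphi)$ implies $S(\id)$, and $S_1(\varphi)$ implies $S_1(\id)$.
\end{lem}
\begin{pf}
Let $(\pi,\Hil,\Omega)$ be the GNS triple of $\varphi$. On the Hilbert $A$-module $\Hil\otimes A$ let $A$ act from the left by $\pi\otimes1$, and let $G$ act by
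$$
g\cdot(\pi(a)\Omega\otimes b)=\pi(\alpha_g(a))\Omega\otimes\alpha_g(b).
$$

We claim that $\id_A$ is a pointwise limit of maps $\Psi_w(x)=\lan w,xw\ran$ with $w\in\Hil\otimes A$. By nuclearity it is a limit of compositions $\tau\sigma$ of unital completely positive maps $\sigma:A\to M_k$ and $\tau:M_k\to A$. A completely positive map $M_k\to A$ is a finite sum of maps $m\mapsto c^*mc$ with $c\in M_{k1}(A)$. Replacing $\sigma$ by a direct sum of copies of itself, we may suppose that there is only one summand. Since $\pi$ is faithful and $\pi(A)$ contains no non-zero compact operator, Glimm's lemma \cite[Section 1.7]{BO} approximates $\sigma$ by maps $x\mapsto(\lan v_a,\pi(x)v_b\ran)_{ab}$ with $v_a\in\Hil$. Then $w=\sum_av_a\otimes c_a$ proves the claim.

Let $\xi_1,\ldots,\xi_r\in C_c(G)$ and $F,K,\eps$ be given. Let $X=L^2(G)\otimes\Hil\otimes A$ with the diagonal action of $G$. Define $\tilde\xi_i\in X$ as the function $h\mapsto\xi_i(h)\,h\cdot w$. Then
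$$
\lan\tilde\xi_i,x\,(g\cdot\tilde\xi_j)\ran=\int\overline{\xi_i(h)}\,\xi_j(g^{-1}h)\,\alpha_h\Psi_w\alpha_h^{-1}(x)\,dh.
$$
The supports of the $\xi_i$ are compact. So we can choose $w$ such that this is within $\eps/3$ of $\lan\xi_i,\lambda_g\xi_j\ran x$ for all $x\in F$ and $g\in G$. With a further error of $\eps/3$ we replace $\tilde\xi_i$ by a finite sum $\zeta_i=\sum_l\eta_l\otimes\pi(a_{il})\Omega\otimes b_{il}$. Take columns $y_l$ from $S(\varphi)$ for the vectors $\eta_l$ and the compact set of all $a_{il}^*x\alpha_g(a_{jl'})$ with $x\in F$, $g\in K$. Put $y_i'=\sum_la_{il}y_lb_{il}$. Then $y_i'^*x\alpha_g(y_j')$ is as close as we wish to
$$
\sum_{l,l'}\lan\eta_l,\lambda_g\eta_{l'}\ran\,\varphi(a_{il}^*x\alpha_g(a_{jl'}))\,b_{il}^*\alpha_g(b_{jl'})=\lan\zeta_i,x\,(g\cdot\zeta_j)\ran.
$$
The $y_i'$ have the same length as the $y_l$, so both implications follow.
\end{pf}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

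Let $A=\Oi$ with the quasi-free action $\alpha$ defined by $U$. A {\em Hilbert space in $A$} is a closed subspace $L$ with $L^*L\subset\C1$. If $L$ and $L'$ are $\alpha$-invariant Hilbert spaces in $A$, so is the closed span $LL'$ of their products, and $LL'\cong L\otimes L'$ as representations of $G$. In particular $H^n$ carries $U^{\otimes n}$.

The monomials $\mu_1\cdots\mu_a\nu_b^*\cdots\nu_1^*$ with $\mu_i,\nu_i\in H$ are total in $A$. The vacuum state $\varphi$ vanishes on those with $a+b>0$. It is invariant, and in its GNS representation on the Fock space $\alpha$ is implemented by $\Gamma(U)$, which fixes the vacuum vector $\Omega$.

The spaces $H^n$ are not mutually orthogonal in $A$. We get around this by attaching a different prefix to each power that we use.

\begin{lem}\label{B1}
Suppose that $\Gamma(U)$ weakly contains $\lambda$. Then there are an invariant Hilbert space $L$ in $A$ and isometries $V_n:L^2(G)\to L$ such that, for each $f\in L^2(G)$, we have $\|\alpha_g(V_nf)-V_n\lambda_gf\|\to0$ uniformly on compact subsets of $G$.
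\end{lem}
\begin{pf}
Let $P,Q\subset H^2$ be the spaces of symmetric and of antisymmetric tensors. They are non-zero and invariant, and $P^*Q=0$. Hence $(P^jQ)^*P^{j'}Q=0$ for $j\neq j'$. Let $\rho_{j,n}$ be the representation of $G$ on $P^jQH^n$. The sum $\bigoplus_n\rho_{j,n}\cong\rho_{j,0}\otimes\Gamma(U)$ weakly contains $\rho_{j,0}\otimes\lambda$, which is a multiple of $\lambda$. Thus
$$
\sup_n\|\rho_{j,n}(a)\|\geq\|\lambda(a)\|
$$
for every $j$ and every $a$ in the unitization $D$ of $C^*(G)$.

Let $(a_j)_{j\geq1}$ run infinitely often through each element of a countable dense subset of $D$. Choose $n_j$ with $\|\rho_{j,n_j}(a_j)\|>\|\lambda(a_j)\|-1/j$. The closed span $L$ of the spaces $P^jQH^{n_j}$ is an invariant Hilbert space in $A$, carrying $\rho=\bigoplus_j\rho_{j,n_j}$. For every $a\in D$ the essential norm of $\rho(a)$ is at least $\|\lambda(a)\|$. By Voiculescu's theorem \cite[Section 1.7]{BO} there are isometries $V_n$ with $\|\rho(a)V_n-V_n\lambda(a)\|\to0$ for all $a\in D$.

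For $a\in C^*(G)$ and a compact $K\subset G$, the set of translates $ga$ with $g\in K$ is compact in $C^*(G)$. This gives the assertion for vectors of the form $f=\lambda(a)f'$, and such vectors are dense.
\end{pf}

\noindent{\em Proof of Theorem \ref{T2}.}
Suppose that $\Gamma(U)$ weakly contains $\lambda$. By \ref{A1} and \ref{A2} it suffices to verify $S_1(\varphi)$. Let $\xi_1,\ldots,\xi_r\in C_c(G)$, let $F$ be a finite set of monomials, and let $K\subset G$ be a compact set containing $e$. For a unit vector $\eta\in H$ define $\tilde\xi_i\in H\otimes L^2(G)$ by $\tilde\xi_i(h)=\xi_i(h)U_h\eta$, and put
$$
y_i=(1\otimes V_n)\tilde\xi_i\in H\otimes L=HL\subset A.
$$
The map $\xi\mapsto\tilde\xi$ is an isometry which intertwines $\lambda$ with $U\otimes\lambda$. Hence, for fixed $\eta$, we have $y_i^*\alpha_g(y_j)\to\lan\xi_i,\lambda_g\xi_j\ran1$ uniformly on $K$ as $n\to\infty$. For $\nu\in H$ we have, independently of $n$,
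$$
\|\nu^*\alpha_g(y_i)\|^2=\int|\xi_i(h)|^2\,|\lan\nu,U_{gh}\eta\ran|^2\,dh .
$$
As $\eta\to0$ weakly, this tends to zero uniformly for $g\in K$. If $x\neq1$ is a monomial in $F$, then $x$ either begins with some $\mu\in H$ or ends with some $\nu^*$. Accordingly $y_i^*x$ or $x\alpha_g(y_j)$ is small, while $\varphi(x)=0$. Choosing first $\eta$ and then $n$ gives (\ref{S}).

Conversely, let $s$ be as in the definition of isometric shift-absorption. Let $(y_n)$ represent $s(\xi)$ for a unit vector $\xi$. The functions
$$
g\mapsto\varphi(y_n^*\alpha_g(y_n))=\lan y_n\Omega,\Gamma(U)_gy_n\Omega\ran
$$
converge boundedly and pointwise to $\lan\xi,\lambda_g\xi\ran$. Integrating against $f^**f$ gives $\|\lambda(f)\xi\|\leq\|\Gamma(U)(f)\|$ for $f\in L^1(G)$.
\hfill$\square$\vspace{3mm}

\noindent{\em Proof of Theorem \ref{T1}.}
By \ref{known}, (1) implies (2), which implies (3). If (3) holds, the representation of the crossed product on the Fock space is faithful, so the generator of $\Gamma(U)$ has spectrum $\R$. This spectrum is the closed subsemigroup generated by $0$ and the spectrum of the generator of $U$. Hence it equals $\R$ exactly when (4) holds. In that case $\Gamma(U)$ weakly contains $\lambda$, and (1) follows from \ref{T2} and \ref{known}.
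\hfill$\square$

\section{Proof of Theorems \ref{T3} and \ref{T4}}

From now on $\alpha$ is a flow and $B=A\times_\alpha\R$. For $f\in L^1(\R)$ we write
$$
\hat f(p)=\int f(t)e^{ipt}dt,\qquad\alpha_f=\int f(t)\alpha_t\,dt,\qquad\lambda(f)=\int f(t)\lambda_t\,dt,
$$
where $\lambda_t$ also denotes the canonical unitary multiplier of $B$. The Arveson spectrum is denoted by $\Sp$, so that $\Sp(a)\subset\{p\}$ means $\alpha_t(a)=e^{ipt}a$. If all entries of a matrix $V$ have spectrum in $[p-\delta,p+\delta]$, then Bernstein's inequality gives
\begin{equation}\label{bern}
\|\alpha_t(V)-e^{ipt}V\|\leq\delta|t|\,\|V\|.
\end{equation}

The heart of the matter is the following result, which will be proved in the next section.

\begin{prop}\label{main}
Let $\alpha$ be a pointwise outer flow on a unital separable nuclear simple C$^*$-algebra $A$ such that $B$ is simple. Let $\varphi$ be an invariant state. For any $p\in\R$, finite $F\subset A$ and $\delta,\eps>0$ there is a column $V$ over $A$, whose entries have spectrum in $[p-\delta,p+\delta]$, such that
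$$
\|V^*xV-\varphi(x)1\|<\eps,\qquad x\in F.
$$
\end{prop}

\begin{lem}\label{C1}
Under the assumptions of \ref{main}, $\alpha$ satisfies $S(\varphi)$ and $S(\id)$.
\end{lem}
\begin{pf}
Let $\xi_1,\ldots,\xi_r$ have Fourier transforms in $C_c(\R)$. By the Plancherel theorem and Riemann sums, the functions $\lan\xi_i,\lambda_t\xi_j\ran$ are approximated uniformly on $K$ by finite sums $\sum_l\overline{c_{il}}c_{jl}e^{ip_lt}$. By \ref{main} and (\ref{bern}) there are columns $V^{(l)}$ with $V^{(l)*}x\alpha_t(V^{(l)})$ arbitrarily close to $e^{ip_lt}\varphi(x)1$ for $x\in F$ and $t\in K$. Let $y_i$ be obtained by stacking the columns $c_{il}V^{(l)}$. This proves $S(\varphi)$. Since $A$ has an outer automorphism it is infinite-dimensional, and \ref{A2} applies.
\end{pf}

\noindent{\em Proof of Theorem \ref{T3}.}
Suppose that $\alpha\otimes\id$ is a Rohlin flow. Then $B\otimes\Oi$, and hence $B$, is simple by \ref{known}. An inner automorphism acts trivially on central sequences, so $\alpha$ is pointwise outer.

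Conversely, an invariant state exists because $A$ is unital. So $\alpha$ satisfies $S(\id)$ by \ref{C1}. Let $y_i=(y_{il})_{l=1}^m$ be columns as in (\ref{S}). Since $\Oi\cong\Oi^{\otimes\infty}$, there are isometries $t_1,\ldots,t_m\in\Oi$ with orthogonal ranges which commute, as precisely as we like, with a given finite set of elements $z\in\Oi$. For $y_i'=\sum_ly_{il}\otimes t_l$ we get
$$
y_i'^*(x\otimes z)(\alpha_t\otimes\id)(y_j')\approx y_i^*x\alpha_t(y_j)\otimes z
$$
uniformly in $t$. Hence $\alpha\otimes\id$ satisfies $S_1(\id)$, and we conclude by \ref{A1} and \ref{known}.
\hfill$\square$\vspace{3mm}

For \ref{T4} we have to extract information about $A$ from the pure infiniteness of $B$. Let $A$ act faithfully on $\Hil$. Represent $B$ on $\Hil\otimes L^2(\R)$ by $1\otimes\lambda_t$ and $(\pi(a)\xi)(s)=\alpha_{-s}(a)\xi(s)$. Let $e(\cdot)$ be the spectral measure with $\lambda_t=\int e^{ipt}de(p)$. For $\xi\in L^2(\R)$ we regard $1\otimes\xi$ as an operator from $\Hil$ to $\Hil\otimes L^2(\R)$, and we put $y_{\eta,\xi}=(1\otimes\eta)^*y(1\otimes\xi)$. For $y\in C_c(\R,A)$ we have
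\begin{equation}\label{slice}
y_{\eta,\xi}=\iint\overline{\eta(s)}\,\alpha_{-s}(y(t))\,\xi(s-t)\,dt\,ds .
\end{equation}
It follows that $y_{\eta,\xi}\in A$ and $\alpha_t(y_{\eta,\xi})=y_{\lambda_t^*\eta,\lambda_t^*\xi}$ for all $y\in B$. Thus, for compact intervals $I$ and $J$,
\begin{equation}\label{spec}
\Sp(y_{\eta,\xi})\subset I-J\qquad\mbox{if }\ \eta=e(I)\eta\ \mbox{ and }\ \xi=e(J)\xi .
\end{equation}

\begin{lem}\label{C2}
Suppose that $B$ is simple and purely infinite. For any integer $m\geq1$ and $T,\eps>0$ there are an integer $N$ and $W\in M_{N,mN+1}(A)$ such that
$$
\|W^*\alpha_t(W)-1\|<\eps,\qquad|t|\leq T.
$$
\end{lem}
\begin{pf}
Let $\delta,\eps'>0$ be small. Choose a Schwartz function $\xi_0$ of norm one such that $\hat\xi_0$ is supported in $[-3\delta/2,3\delta/2]$ and $\sum_n|\hat\xi_0(p+2n\delta)|^2$ is constant. The translates $\xi_n=\lambda_{n\pi/\delta}\xi_0$, $n\in\Z$, are orthonormal. The projection $P$ onto their closed span satisfies
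$$
e([-\delta/2,\delta/2])\leq P\leq e([-2\delta,2\delta]).
$$
Let $d=\lambda(f)\neq0$ and $c=\lambda(f_0)$, where $\hat f$ and $\hat f_0$ are real, smooth and compactly supported, $\hat f$ is supported in $[-\delta/2,\delta/2]$, and $\hat f_0=1$ on $[-2\delta,2\delta]$. Then $Pd=d$ and $cP=P$.

Put $r=m+1$. Since $B$ is purely infinite and simple, there are $b_1,\ldots,b_r\in C_c(\R,A)$ with
$$
\|(b_i^*d^2b_j)_{ij}-c^2\otimes1_r\|<\eps'.
$$
Hence the infinite matrix $X$ with entries $X_{n,(i,k)}=(db_i)_{\xi_n,\xi_k}$ satisfies $\|X^*X-1\|<\eps'$. By (\ref{slice}), applied to the Schwartz functions $d\xi_n$ and $\xi_k$, we have $\|X_{n,(i,k)}\|\leq\kappa_{n-k}$ for a summable sequence $(\kappa_n)$. So for some $R$ the part of $X$ with $|n-k|>R$ has norm less than $\eps'$.

Let $W$ be the submatrix with $|k|\leq L$ and $|n|\leq L+R$. Then $\|W^*W-1\|<\eps'+\eps'^2$. It has $N=2L+2R+1$ rows and $r(2L+1)$ columns. For large $L$ the latter number is at least $mN+1$, and we discard the surplus columns. By (\ref{spec}) the entries of $W$ have spectrum in $[-4\delta,4\delta]$, so (\ref{bern}) finishes the proof.
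\end{pf}

\noindent{\em Proof of Theorem \ref{T4}.}
Suppose (1). Pointwise outerness follows as in the proof of \ref{T3}. The rest of (2) follows from \ref{known}, since $\alpha\otimes\id$ is a Rohlin flow on $A\otimes\JS\cong A$.

Suppose (2). The Rohlin property is invariant under cocycle conjugacy. So by \ref{A1}, \ref{A2} and \ref{known} it suffices to verify $S_1(\varphi)$ for the flow $\alpha\otimes\id$ on $A\otimes\JS$ and an invariant state $\varphi$. We denote this flow again by $\alpha$. It satisfies the assumptions of \ref{main}, and hence $S(\varphi)$.

Let $y_i=(y_{il})_{l=1}^m$ be columns as in (\ref{S}). Write $\JS=\JS^{\otimes\infty}$. We may suppose that $F$ and all $y_{il}$ lie in the tensor product of $A$ with finitely many of the factors. Below, $\JS$ stands for one further factor. Take $N$ and $W\in M_{N,mN+1}(A)$ from \ref{C2}, with $K\subset[-T,T]$.

By \cite[Lemma 4.2]{Ror} there is a positive $a\in\JS$ with $mN[a]\leq[1]\leq(mN+1)[a]$ in the Cuntz semigroup. The second inequality gives $\delta>0$ and elements $d_1,\ldots,d_{mN+1}\in\overline{(a-\delta)_+\JS}$ with $\sum_kd_k^*d_k=1$. Let $g$ be a non-negative continuous function which vanishes near $0$ and equals $1$ on $[\delta,\infty)$. The first inequality gives elements $c_{ln}\in\JS$, for $l\leq m$ and $n\leq N$, with $c_{ln}^*c_{l'n'}=\delta_{ll'}\delta_{nn'}g(a)$. Note that $g(a)d_k=d_k$. Put
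$$
y_i'=\sum_{l,n,k}y_{il}W_{nk}\otimes c_{ln}d_k .
$$
Then
$$
y_i'^*x\alpha_t(y_j')=\sum_{k,k'}\big(W^*\,y_i^*x\alpha_t(y_j)\,\alpha_t(W)\big)_{kk'}\otimes d_k^*d_{k'} .
$$
The matrix in parentheses is close to the scalar $\lan\xi_i,\lambda_t\xi_j\ran\varphi(x)$, with an error that does not depend on $m$ or $N$. The map $X\mapsto\sum X_{kk'}\otimes d_k^*d_{k'}$ is unital and completely positive. This proves $S_1(\varphi)$.
\hfill$\square$

\section{Proof of Proposition \ref{main}}

Throughout this section $A,\alpha,B$ and $\varphi$ are as in \ref{main}. The dual flow is given by $\hat\alpha_h(a)=a$ for $a\in A$ and $\hat\alpha_h(\lambda_t)=e^{-iht}\lambda_t$. We start with three lemmas on C$^*$-algebras.

\begin{lem}\label{D1}
Let $D$ be a simple C$^*$-algebra, $\psi$ a state of $D$, $c\in D$ a positive contraction, and $\theta_1,\ldots,\theta_n$ outer automorphisms of $D$, where $n\geq0$. For any compact $F\subset D$ and $\eps>0$ there is a column $b$ over $D$ with $\|b\|\leq1$ such that
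$$
\|b^*yb-\psi(y)c^2\|<\eps,\qquad\|\theta_i(b)^*yb\|<\eps
$$
for all $y\in F$ and all $i$.
\end{lem}
\begin{pf}
We may suppose that $F$ is finite. Stacking columns shows that the states for which the lemma holds form a convex set, and this set is weak$^*$ closed in the state space. So we may suppose that $\psi$ is pure.

By excision \cite{AAP} there is a positive $a\in D$ of norm one such that $a(y-\psi(y))a$ is small for $y\in F$. By Kishimoto's lemma \cite[Lemma 1.1]{K81}, for given $y$ and $i$, every non-zero hereditary subalgebra contains a positive $a$ of norm one such that $\theta_i(a)ya$ is small. In either estimate, replacing $a$ by its spectral projection for $(1/2,1]$ costs a factor of at most $4$. Applying these facts successively, we find a non-zero open projection $q\in D^{**}$ with
$$
\|q(y-\psi(y))q\|<\eps/2,\qquad\|\theta_i(q)yq\|<\eps
$$
for all $y\in F$ and all $i$. Since $D$ is simple, there is a column $b=qb$ over $D$ with $\|b\|\leq1$ and $b^*b$ arbitrarily close to $c^2$.
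\end{pf}

\begin{lem}\label{D2}
The automorphism $\hat\alpha_h$ of $B$ is outer for $h\neq0$.
\end{lem}
\begin{pf}
Suppose that $\hat\alpha_h=\Ad w$ for a unitary multiplier $w$. Each $\hat\alpha_s(w)$ implements the same automorphism. Since $B$ is simple, $\hat\alpha_s(w)=e^{-isT}w$ for some $T\in\R$. The unitary $u=w\lambda_T^*$ is fixed by $\hat\alpha$ and satisfies $\lambda_tu\lambda_t^*=e^{iht}u$. By Landstad's characterization of $A$ \cite[Section 7.8]{Ped} we have $u\in A$. As $w$ commutes with $A$, we get $\alpha_T=\Ad u^*$. Hence $T=0$, so $u$ is a scalar and $h=0$.
\end{pf}

We call $\mu\in A^*$ an {\em eigenfunctional} if $\mu\alpha_t=e^{iht}\mu$ for some $h\in\R$ and all $t$.

\begin{lem}\label{D3}
Let $F\subset A$ be finite. For each $x\in F$ let $\mu_x\in A^*$ be the sum of an absolutely convergent series of eigenfunctionals. For any $p\in\R$ and $\delta,\eps>0$ there is a column $\zeta$ over $A$, whose entries have spectrum in $[p-\delta,p+\delta]$, such that
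$$
|\mu_x(\zeta^*x\zeta)-\varphi(x)\mu_x(1)|<\eps,\qquad x\in F.
$$
\end{lem}
\begin{pf}
Let $\psi$ be the state of $B$ given by $\psi(b)=\int\varphi(b(t))e^{ipt}dt$ for $b\in L^1(\R,A)$. Choose positive contractions $d=\lambda(f)$ and $c=\lambda(f_0)$ such that $\hat f(p)=1=\hat f_0(0)$ and $\hat f$ is supported in $[p-\delta,p+\delta]$. Then $\psi(dxd)=\varphi(x)$.

Let $S\subset\R\setminus\{0\}$ be finite and $\eps'>0$. By \ref{D1} and \ref{D2} there is a column $b$ over $L^1(\R,A)$, of norm at most one over $B$, such that
$$
\|(db)^*x\,db-\varphi(x)c^2\|<\eps',\qquad\|\hat\alpha_h(db)^*x\,db\|<\eps'
$$
for $x\in F$ and $h\in S$. Put
$$
\zeta=\int(db)(t)\,dt=\alpha_f\Big(\int b(t)\,dt\Big).
$$
Its entries have the required spectrum. We have no bound for $\|\zeta\|$, but eigenfunctionals only see the norm of $b$, as we now show.

Let $\mu\alpha_t=e^{iht}\mu$. There is a unique positive functional $|\mu|$ of norm $\|\mu\|$ with $|\mu(a)|^2\leq\|\mu\|\,|\mu|(a^*a)$ for all $a$ \cite[3.6.7]{Ped}. By uniqueness it is invariant. Let $\Omega$ be the cyclic vector of its GNS representation, which we extend to $B$ so that $\lambda_t\Omega=\Omega$. There is a unique vector $\eta$ with $\mu(a)=\lan\eta,a\Omega\ran$. It satisfies $\|\eta\|\|\Omega\|\leq\|\mu\|$ and $\lambda_t\eta=e^{iht}\eta$. Consequently $\zeta\Omega=db\,\Omega$ and $\zeta\eta=\hat\alpha_h(db)\eta$, and so
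$$
\mu(\zeta^*x\zeta)=\lan\eta,\hat\alpha_h(db)^*x\,db\,\Omega\ran .
$$
Note that $c\Omega=\Omega$, and that $\mu(1)=0$ if $h\neq0$. Hence $|\mu(\zeta^*x\zeta)-\varphi(x)\mu(1)|$ is always at most $2\|x\|\|\mu\|$, and is at most $\eps'\|\mu\|$ if $h\in S\cup\{0\}$. It remains to take $S$ large and $\eps'$ small.
\end{pf}

Next let $M\subset B(\Hil)$ be a von Neumann algebra with separable predual and let $\alpha$ be a flow on $M$ which is ergodic on the center $Z(M)$. Define $\pi$ as in Section 4, and put
$$
\tilde M=\big(\pi(M)\cup1\otimes\lambda(\R)\big)'',\qquad N=\tilde M'\cap\big(M\ovt B(L^2(\R))\big).
$$
The flow $\theta_t=\alpha_t\otimes\Ad\lambda_t^*$ fixes $\tilde M$ pointwise, and (\ref{spec}) holds for $y\in\tilde M$. Since $\lambda(\R)''$ is maximal abelian, $N\subset M\ovt\lambda(\R)''$. In particular $\theta_t=\alpha_t\otimes\id$ on $N$.

Let $m_s$ be multiplication by $r\mapsto e^{isr}$ on $L^2(\R)$, so that $m_s\lambda_k=e^{isk}\lambda_km_s$. The flow $\beta_s=\id\otimes\Ad m_s$ preserves $\tilde M$, and hence $N$. Identifying $\lambda_k$ with the function $q\mapsto e^{ikq}$, we view elements of $N$ as $M$-valued functions of $q\in\R$. Then $\beta$ acts by translation, and its fixed point algebra in $N$ is $Z(M)\otimes1$. Thus
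$$
\gamma_{(t,s)}=\theta_t\beta_s|N
$$
is an ergodic action of $\R^2$. Let $\Lambda\subset\R^2$ be its Arveson spectrum. By ergodicity it is also the Connes spectrum, hence a closed subgroup.

The next lemma is the resonance property of Houdayer and Marrakchi \cite[Theorem D]{HM}. It is stated there for factors with an invariant trace. We need it without these assumptions, so we give a direct proof.

\begin{lem}\label{D4}
If $(h,k)\in\Lambda$, then $hk\in2\pi\Z$. Consequently $\Lambda$ is $\{0\}\times\R$, or $\R\times\{0\}$, or discrete.
\end{lem}
\begin{pf}
Take $z_n\in N$ of norm one with $\gamma$-spectrum within distance $1/n$ of $(h,k)$. By Bernstein's inequality $z_n$ is a norm-continuous function of $q$. After translating by $\beta$ we may suppose that $y_n=z_n(0)$ satisfies $\|y_n\|\to1$. Again by Bernstein's inequality,
$$
\|z_n(q)-e^{ikq}y_n\|\leq|q|/n,\qquad\|\alpha_t(y_n)-e^{iht}y_n\|\leq|t|/n .
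$$
Hence for each $\eta\in L^2(\R)$,
$$
\|(z_n-y_n\otimes\lambda_k)(1\otimes\eta)\|\to0,\qquad\|(\pi(y_n^*)-y_n^*\otimes m_h)(1\otimes\eta)\|\to0 .
$$
Now $z_n$ commutes with $\pi(y_n^*)$. Applying both products to $1\otimes\eta$ we obtain
$$
\|y_ny_n^*\otimes\lambda_km_h\eta-y_n^*y_n\otimes m_h\lambda_k\eta\|\to0,
$$
that is, $\|y_ny_n^*-e^{ihk}y_n^*y_n\|\to0$. Since $y_ny_n^*$ and $y_n^*y_n$ are positive and their norms tend to $1$, this forces $e^{ihk}=1$.

If $\Lambda$ is not discrete, it contains a line through the origin. The continuous function $hk$ is constant on every translate of this line by a point of $\Lambda$. So the line is a coordinate axis and is all of $\Lambda$.
\end{pf}

\noindent{\em Proof of Proposition \ref{main}.}
We may suppose that $1\in F$ and that the elements of $F$ have compact spectrum. Put $I_j=[p-j\delta,p+j\delta]$. We will find a column whose entries have spectrum in $I_4$, which suffices because $\delta$ is arbitrary. As $V$ runs through such columns, the tuples $(V^*xV)_{x\in F}$ form a convex cone in $A^F$. Suppose that $(\varphi(x)1)_{x\in F}$ is not in its closure. By the Hahn--Banach theorem there is $\omega=(\omega_x)\in(A^*)^F$ such that
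\begin{equation}\label{pos}
\re\sum_x\omega_x(V^*xV)\geq0
\end{equation}
for all $V\in A$ with $\Sp(V)\subset I_4$, while
\begin{equation}\label{neg}
\re\sum_x\varphi(x)\omega_x(1)<0 .
\end{equation}
We shall derive a contradiction.

We first pass to a von Neumann algebra. All the elements $V^*xV$, as well as $1$, have spectrum in one compact set. Choose $\kappa_0,\kappa\in L^1(\R)$ with compactly supported Fourier transforms, such that $\hat\kappa_0=1$ near this set and $\hat\kappa=1$ near the support of $\hat\kappa_0$. Replacing $\omega_x$ by $\omega_x\alpha_{\kappa_0}$, we may suppose that $\omega_x\alpha_\kappa=\omega_x$. The tuples which satisfy this equation, (\ref{pos}) and $\sum_x\|\omega_x\|\leq1$ form a weak$^*$ compact convex set $\mathcal{K}$. So we may choose $\omega$ to be an extreme point of $\mathcal{K}$ which satisfies (\ref{neg}). Then $\sum_x\|\omega_x\|=1$.

Let $z_0\in A^{**}$ be the supremum of the central supports of all $\omega_x\alpha_t$, and put $M=z_0A^{**}$. Since $t\mapsto\omega_x\alpha_t$ is norm-continuous, $M$ has separable predual and $\alpha$ extends to a flow on $M$. We regard $A$ as a subalgebra of $M$.

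Inequality (\ref{pos}) holds for all $V\in M$ with $\Sp(V)\subset I_3$. Indeed, let $V_n\in A$ be a bounded sequence converging strongly to $V$, and let $\hat f$ be $1$ near $I_3$ and supported in $I_4$. Then $\alpha_f(V_n)\to V$ strongly.

If $z\neq0,1$ were an invariant central projection of $M$, then $z\omega$ and $(1-z)\omega$ would be non-zero and, after normalization, would belong to $\mathcal{K}$. Their norms add up to $1$, which contradicts the extremality of $\omega$. Thus $\alpha$ is ergodic on $Z(M)$, and \ref{D4} applies.

Fix a Schwartz function $\xi=e([-\delta,\delta])\xi$ of norm one, and define normal functionals on $M\ovt B(L^2(\R))$ by $\tilde\omega_x(y)=\omega_x(y_{\xi,\xi})$. Let $J$ be a compact interval, $y=(1\otimes e(J))y\in\tilde M$, and $\zeta\in M$. Suppose that $\Sp(\zeta)+J\subset I_2$. We claim that
\begin{equation}\label{pos2}
\re\sum_x\tilde\omega_x\big(y^*(\zeta^*x\zeta\otimes1)y\big)\geq0 .
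\end{equation}
Indeed, for an orthonormal basis $(\eta_l)$ of $e(J)L^2(\R)$, the left side equals $\sum_l\re\sum_x\omega_x(V_l^*xV_l)$ with $V_l=\zeta y_{\eta_l,\xi}$. By (\ref{spec}) we have $\Sp(V_l)\subset I_3$.

\medskip
{\em Case 1: $\Lambda=\R\times\{0\}$.} Here $\beta$ is trivial on $N$, so $N=Z(M)\otimes1$. Thus $\alpha|Z(M)$ is ergodic with full Connes spectrum, and $Z(M)\times_\alpha\R\subset\tilde M$ is a factor \cite[Section XI.2]{Tak}. It therefore contains partial isometries $w_j$ with $\sum_jw_j^*w_j=1$ and $w_jw_j^*\leq1\otimes e(I_1)$. These commute with $M\otimes1$.

Let $W=(W_l)$ be any column over $A$. Summing (\ref{pos2}) over $y=w_j\pi(W_l)$, with $\zeta=1$, we get
$$
\re\sum_x\omega_x\Big(\int|\xi(s)|^2\,\alpha_{-s}\big(W^*\alpha_s(x)W\big)\,ds\Big)\geq0 .
$$
By \ref{D1} for $D=A$ and $c=1$, we can choose $\|W\|\leq1$ such that $W^*\alpha_s(x)W$ is arbitrarily close to $\varphi(x)1$ for $x\in F$ and $s$ in any given compact set. This contradicts (\ref{neg}).

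\medskip
For the other two cases we average into $N$. The algebra $\tilde M$ is the weak closure of a non-degenerate representation of $B$, which is simple and nuclear. By simplicity the projection $1\otimes e([-\delta,\delta])$ has central support $1$ in $\tilde M$. So there are partial isometries $w_j\in\tilde M$, with ranges under this projection, such that $\sum_jw_j^*w_j=1$. By nuclearity $\tilde M$ is injective, hence generated by an increasing sequence of finite-dimensional unital subalgebras \cite[Chapter XVI]{Tak}. Let $\mathcal{E}$ be a pointwise $\sigma$-weak cluster point of the averages of $y\mapsto u^*yu$ over the unitary groups of these subalgebras. Then $\mathcal{E}$ maps $M\ovt B(L^2(\R))$ into $N$ and commutes with $\theta$. Define
$$
\Psi(a)=\mathcal{E}\Big(\sum_jw_j^*(a\otimes1)w_j\Big),\qquad a\in A .
$$
This is a unital completely positive map from $A$ into $N$ with $\Psi\alpha_t=\theta_t\Psi$. Put $\mu_x=\tilde\omega_x\Psi$, so that $\mu_x(1)=\omega_x(1)$. Applying (\ref{pos2}) to the elements $y=w_ju$ we obtain
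$$
\re\sum_x\mu_x(\zeta^*x\zeta)\geq0
$$
for all $\zeta\in A$ with $\Sp(\zeta)\subset I_1$, and so for all columns with such entries. By \ref{D3} this contradicts (\ref{neg}), provided that each $\mu_x$ is the sum of an absolutely convergent series of eigenfunctionals. We now check that it is.

\medskip
{\em Case 2: $\Lambda=\{0\}\times\R$.} Here $\theta$ is trivial on $N$, so each $\mu_x$ is invariant.

\medskip
{\em Case 3: $\Lambda$ is discrete.} By ergodicity the spectral subspace of $N$ at each $g=(h,k)\in\Lambda$ is spanned by a unitary $z_g$. These unitaries span a $\sigma$-weakly dense subspace. The projection onto the spectral subspace at $0$ defines a normal invariant state $\tau$ of $N$ with $\tau(z_g^*z_{g'})=\delta_{gg'}$.

Since $z_g(1\otimes\lambda_k^*)$ is fixed by $\beta$, we have $z_g=u_g\otimes\lambda_k$ for a unitary $u_g\in M$ with $\alpha_t(u_g)=e^{iht}u_g$. Hence
$$
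\tilde\omega_x(z_g)=\omega_x(u_g)\,\lan\xi,\lambda_k\xi\ran .
$$
The first factor is bounded, and it vanishes unless $\hat\kappa(h)=1$. The second factor decreases rapidly in $k$. As $\Lambda$ is a discrete subgroup of $\R^2$, it follows that $\sum_g|\tilde\omega_x(z_g)|<\infty$. The normal functionals $\tilde\omega_x|N$ and $\sum_g\tilde\omega_x(z_g)\,\tau(z_g^*\,\cdot\,)$ agree on every $z_g$, so they are equal. Therefore
$$
\mu_x=\sum_{g\in\Lambda}\tilde\omega_x(z_g)\,\tau\big(z_g^*\Psi(\,\cdot\,)\big),
$$
and each $\tau(z_g^*\Psi(\,\cdot\,))$ is an eigenfunctional of norm at most one. This completes the proof.
\hfill$\square$

\section{Cocycle conjugacy}

Combining \ref{T1} and \ref{T3} with Szab\'o's theorem, \ref{known}(2), we obtain:

\begin{cor}
All quasi-free flows on $\Oi$ with simple crossed product are cocycle conjugate. If $\alpha$ and $\beta$ are pointwise outer flows with simple crossed products on a unital separable nuclear simple C$^*$-algebra, then $\alpha\otimes\id_{\Oi}$ and $\beta\otimes\id_{\Oi}$ are cocycle conjugate.
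\end{cor}

The next result was known for discrete groups \cite{GS} and for compact groups \cite{Iz}.

\begin{cor}
Let $G$ be an amenable second countable locally compact group. Any two quasi-free actions of $G$ on $\Oi$ whose Fock representations weakly contain the regular representation are cocycle conjugate.
\end{cor}
\begin{pf}
Both actions are isometrically shift-absorbing by \ref{T2}. For a quasi-free action the unital embedding $\C\to\Oi$ is a $KK^G$-equivalence \cite{Pim}. By \cite[Section 6]{GS}, two isometrically shift-absorbing actions of an amenable group on unital Kirchberg algebras are cocycle conjugate if there is a $KK^G$-equivalence between them which matches the classes of the unital embeddings of $\C$.
\end{pf}

\begin{rem}\label{ex}
Pointwise outerness cannot be omitted from \ref{T3} or \ref{T4}. The following example is the C$^*$-version of one of the flows studied by Kawahigashi \cite{Ka}. Let $\vartheta$ be irrational and let $A_\vartheta$ be generated by unitaries $u,v$ with $uv=e^{2\pi i\vartheta}vu$. Define
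$$
\alpha_t(u)=e^{2\pi it}u,\qquad\alpha_t(v)=e^{2\pi i\vartheta t}v .
$$
Then $A_\vartheta\times_\alpha\R$ is a twisted crossed product of $C_0(\R)$ by the translation action of $2\pi(\Z+\vartheta\Z)$. This action is free and minimal, so the crossed product is simple. Thus $\alpha\otimes\id$ is a flow on the Kirchberg algebra $A_\vartheta\otimes\Oi$ which absorbs $\id_\JS$ and has a simple purely infinite crossed product. It is not a Rohlin flow, because $\alpha_1=\Ad u$.
\end{rem}

\end{document}
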